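\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GK}{\operatorname{GK}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\co}{\operatorname{co}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{standing}[equation]{Standing Hypothesis}

\begin{document}

\title{Small's dichotomy conjecture for noetherian domains of Gelfand-Kirillov dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
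Let $A$ be a finitely generated noetherian domain of Gelfand-Kirillov dimension two over an uncountable algebraically closed field. We prove that $A$ is primitive or satisfies a polynomial identity, as conjectured by Small. This was known when $A$ has quadratic growth. The main step is to show that if $A$ is not PI, then only finitely many of its prime factor rings have GK-dimension one. The proof works in every characteristic. It degenerates the enveloping algebra of the quotient division ring to a toric surface, and lifts a weak form of Serre duality from there.
\end{abstract}

\maketitle

\section{Introduction}

A first step in the representation theory of a noetherian algebra is to decide which of its prime ideals are primitive. The model answer is the Dixmier-Moeglin equivalence, which identifies the primitive ideals with the rational primes and with the locally closed primes. Bell, Rogalski and Sierra \cite{BRS} established this equivalence for twisted homogeneous coordinate rings of surfaces, where slow growth is reflected in the geometry of an automorphism. They ended by asking for a purely ring-theoretic argument that leads from slow growth to control of the prime spectrum. Finite Gelfand-Kirillov (GK) dimension alone is now known to be insufficient \cite{BLLM}. The test case singled out in \cite{BRS} is GK-dimension two, where the expected answer is the Dichotomy Conjecture of Small. We prove it in the setting in which it is posed there.

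\begin{theorem}\label{main-thm} {\rm [Theorem~\ref{final-thm}]}
Let $k$ be an uncountable algebraically closed field, and let $A$ be a finitely generated noetherian $k$-algebra which is a domain with $\GK A=2$. Then $A$ is either primitive or PI.
\end{theorem}

The closest earlier result is due to Bell \cite{Be2}, who proved the dichotomy for finitely generated prime Goldie algebras of \emph{quadratic growth} over an uncountable field. Other cases come from work on graded domains \cite{AS}, just infinite algebras \cite{FS} and monomial algebras \cite{BS}. Quadratic growth bounds the growth function by $Cn^2$, so that torsion modules have finite multiplicity. GK-dimension two gives only the bound $n^{2+o(1)}$, and no such multiplicity is available. The difference matters. Bell and Smoktunowicz \cite{BS} showed that the conclusion of the next theorem holds for prime monomial algebras of quadratic growth, but can fail for those of GK-dimension two.

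Call a prime ideal $P$ a \emph{curve} if $\GK A/P=1$.

\begin{theorem}\label{curves-thm} {\rm [Theorem~\ref{final-thm}]}
Let $A$ be as in Theorem~\ref{main-thm}. If $A$ is not PI, then it has only finitely many curves.
\end{theorem}

This is a noncommutative counterpart of \cite[Theorem 1.2]{BRS} and of Jouanolou's theorem \cite{Jo}, in which infinitely many invariant hypersurfaces force a first integral. Here no variety is given in advance, and most of the work goes into finding a substitute.

We now describe the structure of the paper. Section~\ref{growth-sec} collects some consequences of slow growth. In Section~\ref{val-sec} we show that curves give rise to valuation rings of the quotient division ring $D$. In Section~\ref{toric-sec} we use one of these to degenerate $D\otimes D^{\rm op}$ to a finite algebra over a commutative torus, in the spirit of Newton-Okounkov bodies \cite{KK,LM}. GK-dimension two forces near equality in the Brunn-Minkowski inequality at suitable scales. By the stability theorem of Christ \cite{Ch} and Figalli and Jerison \cite{FJ}, the degenerate ring is then close to the coordinate ring of a projective toric surface. In Section~\ref{dual-sec} we lift resolutions from that surface. The outcome is a finite-dimensional bimodule which plays the part that $\Ext^2(D,D\otimes D)$ plays in Van den Bergh duality \cite{VdB}, although nothing is assumed about the homological properties of $A$. In Section~\ref{der-sec} this bimodule supplies analogues of the Cauchy kernel of an algebraic curve, and these rule out infinitely many curves. Section~\ref{summary-sec} assembles the proof.

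\section{Growth and commuting elements}\label{growth-sec}

\begin{standing}
Until Section~\ref{summary-sec}, $k$ is uncountable and algebraically closed, and $A$ is a finitely generated, left and right noetherian $k$-algebra. We assume that $A$ is a domain, that $\GK A=2$, and that $A$ is not PI. Its quotient division ring is $D$.
\end{standing}

Unadorned dimensions and tensor products are over $k$. Fix a generating subspace $V$ with basis $1,v_1,\dots,v_g$, and put $h(n)=\dim V^n$. By Bergman's gap theorem \cite{KL}, $n^2/2\le h(n)\le n^{2+o(1)}$.

Proper factors of $A$ have GK-dimension at most one. They are therefore PI, and the prime ones are finite over their centers \cite{SSW}. Thus a nonzero prime is a curve or has finite codimension, and curves have height one. Infinitely many height one primes have zero intersection, so only finitely many have any given PI degree. In particular there are countably many. By Jategaonkar's theorem on fully bounded noetherian rings \cite[Chapter 9]{GW}, a finitely generated unfaithful $A$-module is residually finite-dimensional.

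Averaging shows that for $1\le e\le n_0$ there is $n\in[n_0,2n_0]$ with
\begin{equation}\label{avg-eq}
h(n+e)-h(n)\le e\,n_0^{1+o(1)}.
\end{equation}
If $a,b\in V^e$ and $a\neq 0$, then $\{w\in V^n : a^{-1}bw\in V^n\}$ has codimension at most $h(n+e)-h(n)$ in $V^n$, and similarly on the other side. This has two consequences. First, any $r$ such fractions can be multiplied into $V^n$ by a single nonzero element of $V^n$, with $n=O((re)^2)$. Second, for any finite-dimensional $U\subseteq D$ there are arbitrarily large $n$ for which $\{w\in V^n: UwU\subseteq V^n\}$ has codimension at most $n^{1+o(1)}$. We call such $n$ \emph{good} for $U$, always taking $1\in U$.

For subfields of $D$ itself the next lemma is contained in \cite{Be3}.

\begin{lemma}\label{comm-lem}
Let $k'/k$ be a field extension, let $D'$ be the quotient division ring of $A\otimes k'$, and let $E=k'(z_1,z_2)$ be a rational function field. No nonzero $k'$-central $(D',E)$-bimodule is finite-dimensional over $D'$.
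\end{lemma}

\begin{proof}
We work over $k'$. Suppose that $D'^l$ is such a bimodule. Let $L$ be the span of $1,z_1,z_2$, and let $U=(V^p\otimes k')^l$ with $p$ large and good. Then $U$ has codimension at most $\beta=p^{1+o(1)}$ in $VU+UL$.

We first use the argument of Petridis \cite{Pe}, in its linear form \cite{Le}. Choose $0\neq U'\subseteq U$ minimizing $\alpha=\dim U'L/\dim U'$. Then $\dim U'CL\le\alpha\dim U'C$ for every finite-dimensional $C\subseteq E$. Indeed, adjoining $c$ to $C$ raises $\dim U'C$ by $\dim U'/U''$, where $U''=\{w\in U':wc\in U'C\}$, and raises $\dim U'CL$ by at most $\dim U'L/U''L\le\alpha\dim U'/U''$. For $j=\lfloor\dim U/\beta\rfloor$ this gives
\[
\tfrac12 j^2\dim_E U'E\le\dim U'L^j\le 3\dim U'.
\]

For $\lambda>0$ choose an $E$-subspace $W_\lambda$ maximizing $\dim(U\cap W)-\lambda\dim_EW$. We have just seen that $W_\lambda\ne0$ for $\lambda\le\lambda_0=j^2/10=p^{2-o(1)}$. Let $0\ne v\in V$, and let $r$ be the $E$-dimension of $(vW_{\lambda+2\beta}+W_\lambda)/W_\lambda$. By maximality, the image of $vU\cap vW_{\lambda+2\beta}$ in this quotient has dimension at least $(\lambda+2\beta)r$, and that of $U\cap vW_{\lambda+2\beta}$ has dimension at most $\lambda r$. The first exceeds the second by at most $\beta$, so $r=0$. Thus $VW_{\lambda+2\beta}\subseteq W_\lambda$. Since $A$ is not PI, no nonzero finite-dimensional $E$-subspace is $V$-stable. Hence some $\lambda\ge\lambda_0/2$ has $\dim_EW_\lambda\ge p^{1-o(1)}$. But $\dim_EW_\lambda\le\dim U/\lambda=p^{o(1)}$.
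\end{proof}

\begin{corollary}\label{flat-cor}
\begin{enumerate}
\item For $x\in D\setminus k$, the centralizer of $x$ in $D$ is finite-dimensional over $k(x)$. In particular, $D$ has center $k$.
\item For any field extension $\Omega/k$, torsionfree $D\otimes\Omega$-modules are flat.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Every subfield of $D$ is finitely generated over $k$ \cite[Corollary 1.3]{Be1}. By the lemma, a maximal subfield of the centralizer is therefore finite over $k(x)$, and then so is the centralizer.

(2) The ring $D\otimes\Omega$ is an Ore domain, so it suffices to show that it has weak dimension at most one. Direct limits and finite separable extensions preserve this property, so let $\Omega=k(z_1,\dots,z_e)$. If the claim fails, then for some finitely generated $D[z]$-module $T$ and some $i\ge2$, the module $\Ext^i(T,D[z])$ is not $k[z]$-torsion. As $D[z]$ is Auslander-regular and Cohen-Macaulay, this module has dimension at most $e-2$, where dimension means the degree of the Hilbert polynomial over $D$. So it has a $k[z]$-torsionfree critical subquotient $C$, of dimension $e'\le e-2$.

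A general $k$-linear form in the $z_i$ is a nonzerodivisor, in large degrees, on any given finitely generated graded $D[z]$-module. Hence Noether normalization applies, and after a change of variables $C$ is finite over $D[z_1,\dots,z_{e'}]$. Being critical, it is torsionfree over this ring. Its localization at the nonzero elements of this ring contradicts Lemma~\ref{comm-lem} or its mirror image, with $k'=k(z_1,\dots,z_{e'})$.
\end{proof}

\section{Curves and valuation rings}\label{val-sec}

The results of this section hold on both sides. For a finitely generated right module $T$, fix a finite-dimensional generating subspace $T_0$ and put $T_n=T_0V^n$. If $T$ is torsion, then $\dim T_n\le n^{1+o(1)}$ by \eqref{avg-eq}. Let $T^u$ be the largest unfaithful submodule of $T$. Then $(T/T^u)^u=0$.

\begin{lemma}\label{thin-lem}
Let $T$ be finitely generated and torsion with $T^u=0$, and let $0\ne s\in V^e$. Then $\dim T_{n+e}/T_ns<\sqrt n$ for infinitely many $n$. Consequently, every unfaithful subquotient of $T$ is finite-dimensional.
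\end{lemma}

\begin{proof}
The module $T$ is a quotient of a finite sum of copies of $\bar X=X/X^u$, for some $X=s_0^{-1}A/A\subseteq D/A$. Let $I=\ann X^u$, and choose $0\neq z=z's\in I$ with $z'\in V^{f-e}$. Let $H=\{x\in X:xz^2=0\}$, with image $\bar H$ in $\bar X$. We claim that $\dim(\bar H\cap\bar X_n)\le n^{o(1)}$.

The right annihilator of a subset of $H$ depends only on the submodule it generates in the noetherian left module $Az^{-2}/A$. So these annihilators satisfy DCC. Since $\bar xa=0$ if and only if $xaI=0$, the annihilators of subsets of $\bar H$ also satisfy DCC. Take a maximal chain $\ann\bar H=J_0\subset\dots\subset J_r=A$ of them, and let $H_i\subseteq\bar H$ be the subspace killed by $J_i$. By maximality, each element of $H_{i-1}\setminus H_i$ defines an embedding of $Y=J_i/J_{i-1}$ in $\bar X$. Thus $Y$ is faithful, and so the nonzero right ideals $\ann Y_n$ decrease strictly. Choose $y_1,\dots,y_n\in Y_n$ such that each $y_l$ survives multiplication by some element that kills $y_1,\dots,y_{l-1}$. If $x_l\in H_{i-1}$ and $\sum x_ly_l=0$, descending induction shows that every $x_l$ lies in $H_i$. Hence
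\[
n\dim\frac{H_{i-1}\cap\bar X_n}{H_i\cap\bar X_n}\le\dim\bar X_{2n+O(1)},
\]
and the claim follows.

Now $X^u\subseteq\ker z\subseteq H$, and $X_nz\cap X^u\subseteq(H\cap X_n)z$. The claim gives
\[
\dim\bigl(X_nz+(X^u\cap X_n)\bigr)\ge\dim X_n-n^{o(1)}.
\]
So $\dim\bar X_{n+f}/\bar X_nz\le\dim X_{n+f}-\dim X_n+n^{o(1)}$, which is less than $n^{1/3}$ infinitely often. This proves the first assertion. For the second, apply the first to a submodule of $T$ and an element $s$ that kills the given quotient.
\end{proof}

\begin{proposition}\label{loc-prop}
Each nonzero element of $A$ is regular modulo all but finitely many curves. The set $\mc C$ of nonzero elements that are regular modulo every curve is an Ore set, and finite-dimensional modules are $\mc C$-torsion. Over $\Lambda=A\mc C^{-1}$, finitely generated torsion modules are unfaithful and have finite length.
\end{proposition}

\begin{proof}
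If $s\ne0$ is not regular modulo a curve $P$, then $A/(sA+P)$ is infinite-dimensional. By Lemma~\ref{thin-lem}, $P$ contains the annihilator of $(A/sA)^u$. Only finitely many curves do so.

Let $J\ne0$ be a right ideal such that every unfaithful quotient of $A/J$ is finite-dimensional. For each curve $P$, some element of $J$ is regular modulo $P$. By the first paragraph these elements can be taken in one finite-dimensional subspace. There are countably many curves, so a very general element of this subspace lies in $\mc C$. Thus $J$ meets $\mc C$.

For the Ore condition it now suffices, by Lemma~\ref{thin-lem}, to show that $(s^{-1}A/A)^u$ is finite-dimensional when $s\in\mc C$. Otherwise it contains an element $q$ with $\dim qV^n>n$ for all $n$. The bimodule $T=AqA\subseteq D/A$ is killed on the right by a nonzero ideal, so it is a finitely generated left module. For its left filtration we have $qV^n\subseteq T_{O(n)}$, and $sqV^n=0$. However, $s$ has finite-dimensional kernel on the unfaithful left module $T^u$, because $s\in\mc C$. Its kernel on $(T/T^u)_n$ has dimension less than $\sqrt n$ infinitely often, by Lemma~\ref{thin-lem}. This is a contradiction.

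Finally, for $T$ finitely generated and torsion, we have shown that $T/T^u$ is $\mc C$-torsion, as are all finite-dimensional modules. The module $T^u$ has finite length modulo finite-dimensional ones, and ideals of $A$ extend to ideals of $\Lambda$. The last assertion follows.
\end{proof}

\begin{proposition}\label{val-prop}
Suppose that $A$ has infinitely many curves. Then there are local principal ideal domains $\Lambda\subseteq\mc O_l\subsetneq D$, for $l\ge1$, with the following properties.
\begin{enumerate}
\item The radical of $\mc O_l$ is $t_l\mc O_l=\mc O_lt_l$, and $\bar{\mc O}_l=\mc O_l/t_l\mc O_l$ is a matrix ring over a function field in one variable over $k$.
\item Each nonzero element of $D$ is a unit of $\mc O_l$ for all large $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enumerate the curves, and choose $z\ne0$ in the first $l$ of them. Let $P$ be a curve that kills no composition factor of $\Lambda/z\Lambda$, and let $0\ne c\in P$. The $q\in D$ such that $P$ kills no composition factor of $(q\Lambda+\Lambda)/\Lambda$ form a ring that contains $z^{-1}$ but not $c^{-1}$. So there is a subring $U\supseteq\Lambda[z^{-1}]$ of $D$ maximal subject to $c^{-1}\notin U$.

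Every nonzero one-sided ideal of $\Lambda$ contains a nonzero ideal. Hence $U$ is a directed union of $\Lambda$-bimodules $Y\supseteq\Lambda$ that are finitely generated on both sides. For $0\ne a\in\Lambda$, the right modules $Y/aY$ and $\Lambda/a\Lambda$ have equal length. So $U/aU$, and likewise $U/Ua$, has finite length over $\Lambda$. Thus $U$ is noetherian, and its finitely generated torsion modules are unfaithful of finite length.

Let $\mf m$ be the annihilator of a simple submodule of $c^{-1}U/U$. It is a maximal ideal, and $\mf m^*=\{q:q\mf m\subseteq U\}$ properly contains $U$. The left and right orders of $\mf m$ are finite $U$-modules on one side. So they do not contain $c^{-1}$, and hence they equal $U$. It follows that $\mf m^*\mf m=\mf m\mf m^*=U$. An invertible maximal ideal with artinian factor ring is localizable, and the localization is a principal ideal ring; see \cite{HL} and \cite[Chapters 4 and 5]{MR}. Put $\mc O_l=U_{\mf m}$.

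The simple ring $\bar{\mc O}_l$ has finite length over $\Lambda$, so it acts faithfully on a finite module $\bar{\mc O}_l/\bar{\mc O}_lP'$ over the quotient ring of $A/P'$, for some curve $P'$. It is therefore PI, with finitely generated center of transcendence degree at most one. It is infinite-dimensional, being a $\Lambda$-module. Tsen's theorem now gives (1).

The element $z$ is a unit in the artinian image of $\Lambda$ in $\bar{\mc O}_l$, so none of the first $l$ curves gives a maximal ideal of that image. Hence (2) follows from the first assertion of Proposition~\ref{loc-prop}.
\end{proof}

\section{A toric degeneration}\label{toric-sec}

\begin{standing}\label{inf-hyp}
Until Section~\ref{summary-sec} we also assume, for a contradiction, that $A$ has infinitely many curves.
\end{standing}

Write $\mc O=\mc O_1$, $t=t_1$ and $\bar{\mc O}=M_m(F)$. After multiplying $t$ by a unit, we may assume that conjugation by $t$ acts on $M_m(F)$ entrywise, through an automorphism $\sigma$ of $F$.

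\begin{lemma}
Some place of $F$ has a finite $\sigma$-orbit.
\end{lemma}

\begin{proof}
Write the $t$-adic graded ring of $A$ as $\bigoplus G_nt^n$, with $G_n\subseteq M_m(F)$. Infinitely many $G_n$ are nonzero. Let $\mc S$ be the finite set of poles of $G_0$. Since $A$ is noetherian, $G_n$ is a finitely generated right $\sigma^n(G_0)$-module, so it has bounded poles at each place outside $\sigma^n\mc S$. If $0\ne f\in G_n$, then $G_0f\subseteq G_n$ is infinite-dimensional, because it is $\mc C$-torsionfree. So it has unbounded poles at a place of $\mc S$. Thus $\mc S\cap\sigma^n\mc S\ne\emptyset$ for infinitely many $n$.
\end{proof}

Let $\omega$ be the size of such an orbit, and let $\mf o\subseteq F$ be its semilocal ring. Choose a generator $u$ of the radical of $\mf o$ for which $\sigma(u)/u$ is constant modulo $u$, and lift $u$ to $\mc O$. Let $D_{\ge0}\subseteq\mc O$ be the preimage of $M_m(\mf o)$. For $\gamma=(i,j)$ in $\ZZ^2$, ordered lexicographically, put $\tau^\gamma=t^iu^j$ and $D_{\ge\gamma}=\tau^\gamma D_{\ge0}$. Every nonzero element of $D$ then has a leading term in
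\[
\gr D=\bigoplus_\gamma\kappa\tau^\gamma,\qquad\kappa=M_m(k)^\omega .
\]
Here $u$ centralizes $\kappa$, $t$ permutes its factors cyclically, and $t$ and $u$ commute up to a scalar. Put $\mu=\dim\kappa$ and $\Gamma=\omega\ZZ^2$.

Let $R=D\otimes D^{\rm op}$, which acts on $D$ by $(d\otimes a)\cdot w=dwa$. We identify $D$ with $D\otimes1$, and write $a^\circ=1\otimes a$ and $S_n=D\otimes V^n$. Taking leading terms gives a surjective homomorphism $r\mapsto\bar r$,
\[
\mc R=\sum_\gamma D_{\ge-\gamma}\otimes D_{\ge\gamma}\ \longrightarrow\ \mc G=\bigoplus_\gamma\mc G_\gamma,\qquad\mc G_\gamma=\gr_{-\gamma}D\otimes\gr_\gamma D .
\]
The twists in the two factors cancel: the elements $X^\gamma=(\tau^\gamma)^{-1}\otimes\tau^\gamma$ with $\gamma\in\Gamma$ span a \emph{central} group algebra $k[\Gamma]\subseteq\mc G$. The ring $\mc G$ is a crossed product of $(\kappa\otimes\kappa^{\rm op})[\Gamma]$ by $\ZZ^2/\Gamma$, so it is a finite free Frobenius algebra over $k[\Gamma]$.

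For $W\subseteq R^b$, the \emph{reduction} $\overline W\subseteq\mc G^b$ is the image of $W\cap\mc R^b$. Each nonzero $r\in R^b$ has the form $r'\tau^\gamma$ with $r'\in\mc R^b$ and $\bar r'\ne0$, and we call $\bar r'$ its \emph{leading term}.

Reduction can be done in two steps. Let $\mc R'=\sum_it^{-i}\mc O\otimes t^i\mc O$ and $R_1=\mc R'/t\mc R'$, which is graded by $i$. Then $\mc R$ is the preimage of a subring $\mc R_1\subseteq R_1$, and $\mc G=\mc R_1/u\mc R_1$. The ring $\mc R_1$ is noetherian, being a skew-Laurent extension of a matrix ring over $(\mf o\otimes\mf o)[(u^{-1}\otimes u)^{\pm1}]$.

\begin{lemma}\label{red-lem}
\begin{enumerate}
\item If $W\subseteq S_n^b$ is a left or right $D$-subspace, then $\dim\overline W=\mu\dim_DW$.
\item Let $J\subseteq R$ be the annihilator of $j$ elements of $D$ that are linearly independent over $k$. Then $R/J\cong D^j$ and $\dim\mc G/\bar J=\mu j$.
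\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a basis $a_i$ of $V^n$ with independent leading terms, of degrees $\gamma_i$. The elements $(\tau^{\gamma_i})^{-1}\otimes a_i$ form a $D_{\ge0}$-basis of $S_n\cap\mc R$ on either side. Each step of the reduction intersects a subspace with a lattice, over $\mc O$ or over $\mf o$. The intersection is a free direct summand of the expected rank.

(2) Let $w\in D^j$ be the given tuple. Then $Rw=D^j$ by the density theorem, since $D$ has center $k$. The $\mc O$-module $\mc R'w$ is bounded, so it is free of rank $j$. The coordinates give it a filtration whose factors have the form $t^i\mc O$. Thus $Z_1=\mc R'w/t\mc R'w$ is filtered by the $R_1$-modules $M_m(F)t^i$. In these, finitely generated $\mc R_1$-submodules are finite over $\mf o$. As $\mc R_1$ is noetherian, $\mc R_1w$ is therefore an $\mf o$-lattice in $Z_1$. So $\mc G/\bar J=\mc R_1w/u\mc R_1w$ has dimension $\omega m^2j=\mu j$.
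\end{proof}

Let $\Sigma_n\subseteq\ZZ^2$ be the set of degrees in which $\gr V^n$ is nonzero, and $\Sigma_n'$ the set in which it equals $\gr D$. For nonzero $w\in\gr_\gamma D$ we have $\sum_{i=0}^{\omega-1}\kappa t^iwt^{-i}\kappa=\gr_\gamma D$. Apply this to the leading term of an element $w$ with $UwU\subseteq V^n$, where $U$ is large and $n$ is good. We see that the sets $\Sigma_n'$ contain arbitrarily large squares. Applying it once more, we find $c_0$ and $\gamma_0$ such that
\begin{equation}\label{full-eq}
\Sigma_n+\gamma_0+\{0,\dots,\omega\}^2\subseteq\Sigma'_{n+c_0}\quad\text{for all }n.
\end{equation}
In particular, $h(n)\le\mu|\Sigma_n|\le\mu|\Sigma'_{n+c_0}|\le h(n+c_0)$.

\begin{lemma}\label{ore-lem}
Let $\mc D=\{c\in\mc R:0\ne\bar c\in k[\Gamma]\}$.
\begin{enumerate}
\item A left or right $D$-subspace of $S_{n+c_0}$ of codimension less than $h(n)/(\mu\omega)^2$ meets $\mc D$.
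\item $\mc D$ is a right Ore set of regular elements. Every regular square matrix over $R$ is invertible over $Q=R\mc D^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{full-eq}, $|\Sigma'_{n+c_0}\cap\Gamma|\ge h(n)/\mu\omega^2$, so (1) follows from Lemma~\ref{red-lem}. Elements of $\mc D$ are regular because their reductions are. Let $b\in M_\ell(R)$ be regular and let $r\in R^\ell$. For good $n$, the subspace $\{e\in S_n:re\in bS_n^\ell\}$ has codimension at most $n^{1+o(1)}$, so it meets $\mc D$. Both claims in (2) follow.
\end{proof}

The next result is where the exact value of the GK-dimension is most heavily used.

\begin{proposition}\label{polygon-prop}
There are integers $N\to\infty$ and convex polygons $\Pi=\Pi_N\ni0$, with vertices in $\Gamma$ and inradius tending to infinity, with the following property. Put $H=h(N)$. For each fixed rational $s>0$ we have $h(sN)\sim s^2H$, and the sets $\Sigma_{sN}$, $\Sigma'_{sN}$ and $s\Pi\cap\ZZ^2$ differ in $o(H)$ points.
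\end{proposition}

\begin{proof}
Put $B_n=\Sigma_{n-c_0}+\gamma_0+[0,1]^2$. Since $\Sigma_a'+\Sigma_b\subseteq\Sigma_{a+b}$, \eqref{full-eq} gives $B_a+B_b\subseteq B_{a+b}$. By the Brunn-Minkowski inequality, $f(n)=|B_n|^{1/2}$ is superadditive. Also $f(n)=n^{1+o(1)}$. So for each $r$ there are arbitrarily large $n$ with $f(r!^2n)\le(r!^2+1/r)f(n)$. Superadditivity then gives $if(n)\le f(in)\le(i+1/r)f(n)$ for all $i\le r!^2$. Taking $N=r!\,n$ and $r\to\infty$, we obtain $f(sN)\sim sf(N)$.

The stability theorem \cite[Theorem 1.2]{FJ} says that for measurable plane sets $B$ of positive measure, $|B+B|/|B|\to4$ implies $|\co B|/|B|\to1$. It applies to $B_n$ and to $B_{sN}$. Moreover $\co B_{sN}\supseteq sr!\co B_n$, and the two areas are asymptotically equal. Let $\Pi$ be the convex hull of $\Gamma\cap(\co B_N-\gamma_0)$. All the convex sets involved have inradius tending to infinity. So bounded translations, passing to lattice hulls, and replacing areas by numbers of lattice points all cause errors $o(H)$.
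\end{proof}

\section{A weak form of duality}\label{dual-sec}

In this section $N$ runs through the sequence of Proposition~\ref{polygon-prop}, and \emph{bounded} means bounded independently of $N$. For rational $s\ge0$ put $T_s=\bigoplus_{\gamma\in s\Pi}\mc G_\gamma$. Two subspaces are \emph{close} if their intersection has codimension $o(H)$ in both. Thus $\overline{S_{sN}}$ is close to $T_s$.

We first choose a cyclic $R$-module of dimension comparable to $H$. By Minkowski's second theorem, $\Gamma$ has a basis $\epsilon_1,\epsilon_2$ such that the largest integers $\alpha,\beta$ with $\alpha\epsilon_1,\beta\epsilon_2\in\frac1{100}(\Pi-\Pi)$ have product comparable to $H$. Both tend to infinity. The interior of $\Pi$ contains a $\Gamma$-translate of the parallelogram spanned by $3\alpha\epsilon_1$ and $3\beta\epsilon_2$. Changing $\alpha$ by one if necessary, we may assume that $\gamma=\alpha\epsilon_1+\epsilon_2$ has nonzero first coordinate. There is $\gamma'\in\Gamma$ with $\gamma',\gamma'+\gamma\in\Sigma_N'\cap\Pi$. Choose $x_1,x_2\in V^N$ with leading terms $\tau^{\gamma'+\gamma}$ and $\tau^{\gamma'}$, and put
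\[
x=x_1x_2^{-1},\qquad a=x_1^{-1}\otimes x_1-x_2^{-1}\otimes x_2,\qquad j=\lfloor\alpha\beta/2\mu\rfloor .
\]
Let $J\subseteq R$ be the annihilator of $1,x,\dots,x^{j-1}$, and let $Z=\mc G/\bar J$. Then $a\in J$ and $\bar a=X^{\gamma'}(X^\gamma-1)$. By the Frobenius property, $\Ext^i_{\mc G}(Z,\mc G)=\Ext^i_{k[\Gamma]}(Z,k[\Gamma])$. This vanishes for $i\ne2$, and has dimension $\mu j$ for $i=2$.

The ring $k[\Gamma]/(X^\gamma-1)$ is a Laurent ring in one variable, and the monomials interior to $\Pi$ map onto $\alpha\beta$ consecutive powers of that variable. So they span $k[\Gamma]/\ann Z$, and $T_2\to Z$ is onto.

\begin{lemma}\label{x-lem}
\begin{enumerate}
\item For large $N$, the map $S_{2N}\to R/J$ is onto.
\item Every coset of $aR$ contains an element that either lies in $\mc R$ or has leading term outside $\bar a\mc G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The preceding paragraph also holds with $2j$ in place of $j$. So by Lemma~\ref{red-lem}, the sequences $(r\cdot x^i)_{i\ge0}$ with $r\in S_{2N}$ form a left $D$-space of dimension at least $2j-o(H)\ge j$. This space is shift-invariant. Hence the rank of its projection to the first $i$ terms rises by one at each step until it is full.

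(2) If the coset meets $t\mc R'\subseteq\mc R$, we are done. Otherwise take a representative of maximal $t$-adic order and rescale it, so that it has an image in $R_1\setminus aR_1$. In $R_1$, the element $a$ is a difference of homogeneous units whose degrees differ by some $n>0$. So we may arrange that the image is concentrated in $n$ consecutive degrees. Its leading term is then not a multiple of $X^\gamma-1$.
\end{proof}

Next we resolve $Z$, with bounds that do not depend on the polygon.

\begin{lemma}\label{res-lem}
There are bounded integers $b_i,e_i$, with $b_0=1$, $e_1\ge3$ and $e_2\ge13e_1$, and $b_i\times b_{i-1}$ matrices $\partial_i$ over $T_{e_i}$, for $1\le i\le4$, which begin a free resolution of the left module $Z$. Write $K_0=\bar J$, and let $K_i$ be the left kernel of $\partial_i$. The following hold.
\begin{enumerate}
\item $T_s^{b_i}\partial_i=K_{i-1}\cap T^{b_{i-1}}_{s+e_i}$ for $i\le3$ and $s\ge e_{i+1}$.
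\item For $s$ above a bounded threshold, the complex of columns
\[
T^{b_1}_{s-e_2}\to T^{b_2}_s\to T^{b_3}_{s+e_3}\to T^{b_4}_{s+e_3+e_4}
\]
has cohomology $\Ext^2_{\mc G}(Z,\mc G)$ and $0$ at its two middle terms.
\item The first entry of $\partial_1$ is $\bar a$, and the last rows of $\partial_1$ and $\partial_2$ are zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $\mathbb Q$-graded ring $T=\bigoplus T_s$. Let $p_0\in k[\Gamma\cap\Pi]$ be an interior monomial. Let $p_1,p_2\in k[\Gamma\cap\Pi]$ have no common zero on the boundary of the toric surface of $\Pi$. Adding interior terms, we may assume that $p_1$ and $p_2$ kill $Z$. Give the $p_l$ degree one, so that they form a system of parameters. Normal affine semigroup rings are Cohen-Macaulay, with canonical module spanned by the interior monomials \cite[Theorem 6.3.5]{BH}. Hence $T$ is free over $k[p]=k[p_0,p_1,p_2]$, with a basis in degrees less than $3$. Regularity will mean Castelnuovo-Mumford regularity over $k[p]$.

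Write $\mathbf K_i=\bigoplus_s(K_i\cap T_s^{b_i})$. We construct the $\partial_i$ so that $\mathbf K_i$ has bounded regularity, and so that for $l=1,2$ there is a square matrix $\pi_l$ over $T_{e_i}$ whose rows lie in $K_i$ and which acts on $K_i$ as $p_l^{e_i}$. For $i=0$ take $e_0=1$ and $\pi_l=p_l$. Here $T/\mathbf K_0$ is killed by $p_1,p_2$ and is free over $k[p_0]$ on generators of degree less than $3$, so the regularity is bounded.

Given stage $i$, choose a bounded $e=e_{i+1}$, as large as we wish. Let $r$ be the rank of $\mc G$ over $k[\Gamma]$. The $k[\Gamma]$-module $K_i$ is locally generated by $2rb_i$ elements. For $i=0$ this holds because it contains $(X^\gamma-1)\mc G$, and for $i>0$ because it is projective. As rows of $\partial_{i+1}$ take
\begin{itemize}
\item the rows of $p_1^{e-e_i}\pi_1$ and $p_2^{e-e_i}\pi_2$;
\item $2rb_i$ general elements of $\mathbf K_i$ of degree $e$, which generate $K_i$ at the finitely many common zeros of $p_1$ and $p_2$;
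\item the rows required by (3).
\end{itemize}
The quotient of $\mathbf K_i$ by the $T$-span of these rows is $p_0$-torsion and is killed by $p_1^e$ and $p_2^e$. It is presented in bounded degrees over $k[p]$, hence over $k[p_0]$. So it vanishes above a bounded degree. This gives (1), and bounds the regularity of $\mathbf K_{i+1}$. If $\iota_l$ is the matrix with $\iota_l\partial_{i+1}=p_l^{e-e_i}\pi_l$ that selects those rows, then the new $\pi_l$ is $p_l^e-\partial_{i+1}\iota_l$.

After inverting $p_1$ or $p_2$, the resulting complex of graded modules is split exact in positions at most $3$. So the cohomology modules $H^i$ of its dual, for $i\le3$, are supported on $p_1=p_2=0$. Let $C^i$ be the cokernel of the differential into position $i$. Then $C^i/H^i$ is torsionfree. Hence the local cohomology of $H^i$, which lives in degrees $0$ and $1$, embeds in that of $C^i$. Thus $\operatorname{reg}H^i\le\operatorname{reg}C^i$, and induction on $i$ bounds both. Above its regularity, $H^i$ agrees with its localization at $p_0$, which is $\Ext^i_{\mc G}(Z,\mc G)$ in each degree. This is (2).
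\end{proof}

The zero rows will be lifted using the following lemma. Its proof is a perturbation argument in the manner of Flanders \cite{Fl}.

\begin{lemma}\label{cyc-lem}
Let $O,O'\subseteq R^b$ be left $D$-subspaces with $\dim_D(S_nO+O')/O'<h(n)$. Then there are $o\in O$ and $0\ne z\in V^n$ with $z^\circ O\subseteq S_no+O'$.
\end{lemma}

\begin{proof}
Choose $o$ maximizing $\dim_D(S_no+O')/O'$, and $0\ne c\in S_n$ with $co\in O'$. If $co'\notin S_no+O'$ for some $o'\in O$, then $o+\lambda o'$ gives a larger dimension for general $\lambda\in k$. So $\{c\in S_n:cO\subseteq S_no+O'\}$ is a nonzero $D$-subbimodule of $D\otimes V^n$. As $D$ has center $k$, it contains some $z^\circ\ne0$.
\end{proof}

We say that a matrix has \emph{size} $e$ if its entries lie in $T_{e+o(1)}$ or in $S_{(e+o(1))N}$, as appropriate.

\begin{proposition}\label{lift-prop}
For large $N$ there are $n_i=(e_i+o(1))N$ and $b_i\times b_{i-1}$ matrices $M_i$ over $S_{n_i}$, for $i=1,2$, and a column $\theta\in S_{O(N)}^{b_2}$, with the following properties.
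\begin{enumerate}
\item $M_1$ has entries in $J$, and $z^\circ(J\cap S_{n_1})\subseteq S_{3n_1}^{b_1}M_1$ for some $0\ne z\in V^{3n_1}$.
\item $M_2M_1=0$. For some $0\ne z'\in V^{O(N)}$, every $\rho\in S_{n_2}^{b_1}$ with $\rho M_1=0$ satisfies $z'^\circ\rho\in S^{b_2}_{O(N)}M_2$.
\item $\theta\in M_2Q^{b_1}$, but $\theta\notin M_2R^{b_1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Lifting.} We construct matrices $M_1,\dots,M_4$ over $\mc R$, of sizes $e_i$, with $M_{i+1}M_i=0$. The entries of $M_1$ will lie in $J$, the first being $a$. There will be nonzero $c_i\in k[\Gamma]$ of size $0$ such that, with $\Delta=\operatorname{diag}(c_1,1,\dots,1)$,
\[
\Delta\bar M_1=c_1\partial_1,\qquad\bar M_2=c_2\partial_2\Delta,\qquad\bar M_3=c_3\partial_3,\qquad\bar M_4=c_4\partial_4 .
\]
Such factors change the rank of a matrix on $T_s$ by $o(H)$.

The construction rests on the following remark. Let $K\subseteq\mc G^b$ be a $k[\Gamma]$-submodule, and suppose that for each $s>e$ we have a subspace $E_s$ close to $K\cap T_s^b$. Given boundedly many rows in $K$ of size $e$, there is a nonzero $c\in k[\Gamma]$ of size $0$ that multiplies them all into $E_{e+o(1)}$. Indeed, for fixed $\eta>0$, membership in $E_{e+2\eta}$ imposes $o(H)$ linear conditions on $c\in k[\Gamma\cap\eta\Pi]$, a space of dimension comparable to $H$. Now let $\eta\to0$ slowly.

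For $s\ge2$, Lemma~\ref{red-lem} shows that $\overline{J\cap S_{sN}}$ is close to $\bar J\cap T_s$. The remark gives $M_1$. Suppose that $M_i$ has been found, and let $s\ge e_{i+1}$. The space $S_{sN}^{b_i}M_i$ lies in the left kernel of $M_{i-1}$, or in $J$ if $i=1$. Reducing and using Lemma~\ref{res-lem}(1), we get
\[
\mu\dim_DS_{sN}^{b_i}M_i\le\dim T_s^{b_i}\partial_i+o(H).
\]
The reduction of the left kernel of $M_i$ on $S_{sN}^{b_i}$ is killed by $\bar M_i$. By this inequality it is close to the left kernel of $\bar M_i$ on $T_s^{b_i}$. The remark gives $M_{i+1}$.

Along the way we choose the last rows of $M_1$ and $M_2$ by Lemma~\ref{cyc-lem}, multiplying them on the left by a high power of $t$ so that they reduce to zero. For $M_1$ take $O=J\cap S_{n_1}$, $n=3n_1$ and $O'=S_na$. The hypothesis holds since $h(4n_1)-h(3n_1)<h(3n_1)$. For $M_2$ let $O$ be the left kernel of $M_1$ on $S_{n_2}^{b_1}$, let $n=e_3N$, and let $O'$ be the $S_n$-span of the other rows. Then $(S_nO+O')/O'$ has dimension $o(H)$, by Lemma~\ref{res-lem}(1). This gives (1) and (2).

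\emph{The cocycle.} Apply the same rank comparison to columns, using $M_4M_3=0$ and Lemma~\ref{res-lem}(2). For large fixed $s$, it shows that the reduction of the kernel of $M_3$ on $S^{b_2}_{sN}$ is close to the kernel of $\partial_3$ on $T_s^{b_2}$. The latter maps onto $\Ext^2_{\mc G}(Z,\mc G)$, whose dimension is comparable to $H$. So there is $\theta\in(\mc R\cap S_{sN})^{b_2}$ with $M_3\theta=0$ and $\bar\theta\notin\partial_2\mc G^{b_1}$.

For every large fixed $s$, reduction also shows that $M_2R^{b_1}$ meets the kernel of $M_3$ on $S_{sN}^{b_2}$ in codimension at most $j+o(H)$. The same bound then holds for the codimension of $\{c\in S_{sN}:\theta c\in M_2R^{b_1}\}$. By Lemma~\ref{ore-lem}(1), this subspace meets $\mc D$ once $s$ is large. Thus $\theta\in M_2Q^{b_1}$.

\emph{Nontriviality.} Suppose that $\theta=M_2y$ with $y\in R^{b_1}$. Subtracting an element of $M_1R$, we may assume that the first entry $y_1$ is as in Lemma~\ref{x-lem}(2). If $y\in\mc R^{b_1}$, then $\bar\theta\in\partial_2\mc G^{b_1}$, which is false. So the leading term $\bar y$ of $y$ satisfies $\partial_2\Delta\bar y=0$. As $\Ext^1_{\mc G}(Z,\mc G)=0$, we have $\Delta\bar y=\partial_1\phi$ with $\phi\ne0$. In particular $c_1\bar y_1=\bar a\phi\ne0$. So $y_1\notin\mc R$, and its leading term is $\bar y_1$. But $c_1$ has size $0$, so it is not divisible by the irreducible polynomial $X^\gamma-1$. Hence $\bar y_1\in\bar a\mc G$, contrary to the choice of $y_1$.
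\end{proof}

For $y\in A$ put $\nabla_y=y^\circ-y$, and let $\nabla$ be the column with entries $\nabla_{v_1},\dots,\nabla_{v_g}$. These entries generate the maximal left ideal $I$ of $R$ that annihilates $1\in D$. For $y\notin k$, the element $\nabla_y$ is a monic polynomial in $y^\circ$ over $D$. So it is regular, and is invertible in $Q$. We now prove the main result of this section.

\begin{theorem}\label{dual-thm}
The right $R$-module $\mc X=Q^g/(R^g+\nabla Q)$ has a nonzero submodule that is finite-dimensional over $D$.
\end{theorem}

\begin{proof}
Congruences in this proof are modulo $R$.

\emph{Step 1.} For large $N$ we find $N'=N^{O(1)}$ and a left $D$-linear map $\eta:I\cap S_N\to Q$ such that the column $\eta(\nabla)$ is nonzero in $\mc X$, and
\begin{equation}\label{eta-eq}
\eta(rw)-r\eta(w)\in S_{N'}\qquad\text{for all } r\in S_i,\ w\in I\cap S_{N-i}.
\end{equation}

Write $\theta=M_2\xi$ with $\xi\in Q^{b_1}$. For each $\rho$ as in Proposition~\ref{lift-prop}(2) we have $z'^\circ\rho\xi\in S_{O(N)}$. Choose a left $D$-linear map $\lambda:J\cap S_{n_1}\to S^{b_1}_{3n_1}$ with $z^\circ w=\lambda(w)M_1$, and put $\psi(w)=(z^\circ)^{-1}\lambda(w)\xi$. Let $v$ be one of the $v_i$. Since $2h(9n_1)>h(12n_1+1)$, there are nonzero $f,f'\in1\otimes V^{9n_1}$ with $fz^\circ v^\circ=f'z^\circ$. For $w\in J\cap S_{n_1-1}$, the row $\rho=f\lambda(v^\circ w)-f'\lambda(w)$ has entries in $S_{n_2}$ and kills $M_1$. Moreover
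\[
fz^\circ\bigl(\psi(v^\circ w)-v^\circ\psi(w)\bigr)=\rho\xi .
\]
So all the differences $\psi(v^\circ w)-v^\circ\psi(w)$ lie in $D\otimes U$, where $U$ is spanned by $N^{O(1)}$ fractions with numerators and denominators in $V^{O(N)}$. The rows of $\lambda(M_1)-z^\circ$ also kill $M_1$, so $\psi(M_1)\equiv\xi$.

By Lemma~\ref{x-lem}(1), we may lift the standard basis of $R/J=D^j$ to elements $\zeta_l\in S_{2N}$. Then $I\zeta_l\subseteq J$. Suppose that $\psi(\nabla\zeta_l)\equiv\nabla q_l$ for every $l$, with $q_l\in Q$. Extend $\psi$ linearly to $S_{n_1}$ by setting $\psi(\zeta_l)=q_l$. The extension commutes with each $v^\circ$ modulo $R$, so $\psi(w)\equiv w\psi(1)$ for all $w$. Then $\xi\equiv M_1\psi(1)$, whence $\theta\in M_2R^{b_1}$. This is false. So for some $l$, the map $\eta(w)=\psi(w\zeta_l)$ has $\eta(\nabla)\ne0$ in $\mc X$. Multiplying $\eta$ on the right by a common denominator for $U$, of degree $N^{O(1)}$, we obtain \eqref{eta-eq}.

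\emph{Step 2.} Let $[\eta]$ be the class of $\eta(\nabla)$ in $\mc X$. We bound the growth of $[\eta]S_L$ by placing many copies of it in one small module.

Put $y=v_1$. Subtracting a map $w\mapsto wq$ from $\eta$, we may assume that $\eta(\nabla_y)=0$. Let $j'=\lfloor N/10\rfloor$ and $n=\lceil N^{2/3}\rceil$. Let $O\subseteq S_{j'+1}$ be the subspace that annihilates $1,y,\dots,y^{j'-1}$. Choose $p\in[N/2,N]$ with $h(p)-h(p-1)\le N^{1+o(1)}$, and let $O'=S_{p-1}\nabla_y$. Since $S_nO\subseteq S_p$, Lemma~\ref{cyc-lem} gives $o\in O$ such that $S_no+O'$ contains a unit multiple of $O$. Lemma~\ref{ore-lem}(1) gives $c\in\mc D\cap S_n$ with $co\in O'$.

For $0\le i<j'$ put $\eta_i(w)=\eta(wy^i)$, where $y^i$ means $y^i\otimes1$. This element commutes with $\nabla_y$. So \eqref{eta-eq} gives $\eta_i(O')\subseteq S_{N'}$, and then $s_i=c\,\eta_i(o)\in S_{N'}$.

Suppose that $\sum s_ir_i\in cR$, with $r_i\in R$. Then $\sum\eta_i(o)r_i\equiv0$, and hence $\sum\eta_i(w)r_i\equiv0$ for all $w\in O$. The images of $S_0,S_1,\dots$ in $D^{j'}$ increase strictly until they fill it. So there are $\zeta'_l\in S_{j'}$ with $\zeta'_ly^i-\delta_{il}\in I$. By \eqref{eta-eq},
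\[
\eta_i(\nabla\zeta_l')\equiv\delta_{il}\,\eta(\nabla)+\nabla\eta(\zeta'_ly^i-\delta_{il}).
\]
The entries of $\nabla\zeta_l'$ lie in $O$, so we conclude that $[\eta]r_l=0$ for every $l$.

Letting the $r_i$ range over $S_L$, we deduce that
\[
j'\dim_D[\eta]S_L\le h(L+N')-h(L+N'-n).
\]
By \eqref{avg-eq}, the right side is at most $nLN^{o(1)}$ for a suitable $L=N^{O(1)}$. So $\dim_D[\eta]S_L<L$ when $N$ is large. The chain of subspaces $[\eta]S_i$ therefore stabilizes. Nonzero elements of $1\otimes A$ act injectively, hence bijectively, on its union, which is the required submodule.
\end{proof}

\section{Cauchy kernels}\label{der-sec}

We keep $R$, $Q$, $I$ and $\nabla$, and discard the other notation of Section~\ref{dual-sec}. Let $\xi\in Q^{g\times\ell}$ be a matrix whose columns give a $D$-basis of the submodule in Theorem~\ref{dual-thm}. The action of $1\otimes A$ on this basis defines a homomorphism $\nu:A\to M_\ell(D)$ that sends nonzero elements to invertible matrices. Put $b_y=y^\circ-\nu(y)$ and $B=(b_{v_1}\ \cdots\ b_{v_g})$. Like $\nabla_y$, the matrix $b_y$ is invertible over $Q$ when $y\notin k$. We have
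\begin{equation}\label{main-eq}
\xi B=C+\nabla q,\qquad C\in R^{g\times\ell g},\quad q\in Q^{\ell g}.
\end{equation}

Let $W=D^\ell$ be the space of rows, with $A$ acting on the right through $\nu$. Interchanging the tensor factors identifies $R^\ell$ with the $A$-bimodule $D\otimes W$, in such a way that $rb_y=yr-ry$. Left multiplication by $\nabla_a$ becomes $d\otimes w\mapsto da\otimes w-d\otimes aw$.

The \emph{support} in $Y$ of a tensor $\Phi\in Y\otimes_KM$ is the least $K$-subspace $G$ with $\Phi\in G\otimes_KM$. Its dimension is the \emph{rank} of $\Phi$. If $\Phi$ commutes with $A$, then its supports are submodules. We use the next lemma on both sides.

\begin{lemma}\label{inner-lem}
Let $K\supseteq k$ be a field. Let $Y$ be an $(A,K)$-bimodule with no nonzero subbimodule of finite $K$-dimension, and suppose that an Ore set $\mc S\subseteq A$ acts invertibly on $Y$. Let $M$ be a $(K,A)$-bimodule, and let $\delta:A\to Y\otimes_KM$ be a derivation with $\delta(V)\subseteq Y_0\otimes_KM$.
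\begin{enumerate}
\item Let $M\to F$ be a homomorphism, where $\dim_KF<\infty$ and $F^*$ is $\mc S$-torsion. The induced derivation into $Y\otimes_KF$ is inner, by a unique tensor. Its support $G_F\subseteq Y$ satisfies $VG_F\subseteq G_F+Y_0$.
\item If $M$ embeds in a product of such $F$, and all the $G_F$ lie in one finite-dimensional space $G$, then $\delta$ is inner by a tensor in $G\otimes_KM$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the derivation defines an extension of $F^*$ by $Y$, and localizing at $\mc S$ splits it. The rest is immediate. In (2), the tensors combine to an element of $G\otimes_K\prod F$. Its image in $Y\otimes_K(\prod F/M)$ commutes with $A$, so it is zero.
\end{proof}

\begin{lemma}\label{H1-lem}
We have $q\notin R^{\ell g}+Q^\ell B$. If $\Psi$ is a matrix over $R$ with $B\Psi=0$, then $q\Psi$ has entries in $R$.
\end{lemma}

\begin{proof}
We first show that every derivation $\delta:A\to D\otimes W$ is inner. It takes values in $D\otimes M$ for a finitely generated submodule $M$. For large $l$, $M$ lies in the $A$-module $\mc O_l^\ell$, whose quotients $\mc O_l^\ell/t_l^e\mc O_l^\ell$ are unfaithful. So $M$ is residually finite-dimensional.

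The supports $G=G_F\subseteq D$ of Lemma~\ref{inner-lem} have $\dim VG/G$ bounded. Hence $\dim(G+dG)/G$ is bounded for each $d\in D$. Take $d=t$ and $d=u$. The degrees occurring in $\gr G$ then lie in boundedly many rows and columns of $\ZZ^2$, so $\dim G$ is bounded. As the $G_F$ form a directed family, Lemma~\ref{inner-lem}(2) shows that $\delta$ is inner.

It follows that a row $r\in Q^\ell$ with $rB$ over $R$ lies in $R^\ell$. The same argument with $D$ in place of $W$ shows that an element $r\in Q$ with $\nabla r$ over $R$ lies in $R$. Since $\nabla q\Psi=-C\Psi$, this gives the second assertion. If $q\in R^{\ell g}+\phi B$, then $(\xi-\nabla\phi)B$ has entries in $R$. So $\xi-\nabla\phi$ does too, and the columns of $\xi$ vanish in $\mc X$, which is false.
\end{proof}

For $a\in V^n$ write $\nabla_a=f_a\nabla$, where $f_a$ is a row over $V^n\otimes V^n$, chosen linearly in $a$. Put $\delta_a=f_aC\in(D\otimes W)^g$. Whenever $B\Psi=0$, we have
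\begin{equation}\label{der-eq}
\delta_a\Psi=-\nabla_a\,q\Psi .
\end{equation}
The conditions for a $g$-tuple to be the values of a derivation on $v_1,\dots,v_g$ are given by such matrices $\Psi$, with blocks in $\nu(A)\otimes A$. So by Lemma~\ref{H1-lem}, $\delta_a$ defines a derivation of $A$ into $(D\otimes W)/\nabla_a(D\otimes W)$. On a commutative curve, the model for $\delta_a$ is the commutator of a function with a Cauchy kernel.

\begin{proposition}\label{alg-prop}
Each $x\in A$ is algebraic over $k$ in $\bar{\mc O}_l$ for all large $l$.
\end{proposition}

\begin{proof}
Suppose that $x$ is transcendental in $\bar{\mc O}_l$ for infinitely many $l$, and consider only large such $l$. Let $K=k(x)$. The derivation $\delta_x:A\to D\otimes_KW$ is not inner. For if $\delta_x=rB+\nabla_xr'$ with $r,r'$ over $R$, then \eqref{main-eq} gives $\nabla_x(q+r')=(f_x\xi-r)B$, contrary to Lemma~\ref{H1-lem}. Choose a finitely generated $(A,K)$-subbimodule $M\subseteq D$ and a finite-dimensional $K$-subspace $W_0\subseteq W$ with $\delta_x(V)\subseteq M\otimes_KW_0$.

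The right $K$-space $\bar{\mc O}_l\otimes_{k[x]}K$ is finite-dimensional, and $1\otimes1$ is a nonzero vector in it that commutes with $x$. So the subbimodule $A(1\otimes1)K$ carries a nonzero functional $\lambda_l$ with $\lambda_lx=x\lambda_l$. Let $F_l$ be its quotient dual to $K\lambda_lA$. Each nonzero element of $A$ acts bijectively on $F_l$ for large $l$. Thus reduction in $\mc O_l$ defines maps $M\to F_l$, and $M$ embeds in $\prod F_l$.

Apply Lemma~\ref{inner-lem} with $Y=W$ and $\mc S=A\setminus\{0\}$. This is allowed because $A$ is not PI and the $F_l$ are unfaithful. We obtain $K$-linear maps $\phi_l:K\lambda_lA\to W$, with images $G_l$, such that
\[
\phi_l(\lambda v)-\phi_l(\lambda)v\in W_0\qquad\text{for all }v\in V.
\]
Since $\delta_x$ is not inner, $G=\sum G_l$ is infinite-dimensional over $K$.

We claim that the vectors $w_l=\phi_l(\lambda_l)$ already span an infinite-dimensional space. Otherwise they lie, together with $W_0$, in a finite-dimensional space $W_1$. Choose a finite partial sum $G'$ of the $G_l$ that contains $G\cap W_1$. If $\phi_l(\lambda)\in G'$, then $\phi_l(\lambda v)\in(G'+W_0)\cap G=G'$. By induction $G=G'$, a contradiction.

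Now $xw_l-w_l\nu(x)\in W_0$ for all $l$. So $\{w\in W:xw=w\nu(x)\}$ is infinite-dimensional over $K$. This is the space of $(D,k[x])$-bimodule maps from the simple bimodule $D$ to $W$, and $W$ has length at most $\ell$. So it has dimension at most $\ell$ over the centralizer of $x$. This contradicts Corollary~\ref{flat-cor}(1).
\end{proof}

It remains to rule out the behavior described in Proposition~\ref{alg-prop}. The idea is that it would let an element $a\in V^n$ vanish along about $n^2$ curves, whereas its Cauchy kernel leaves room for only about $n$.

For $0\ne a\in A$, put
\[
L_i=\bar{\mc O}_i/\bar{\mc O}_ia,\qquad Y_l=\mc O_l^\ell/a\mc O_l^\ell .
\]
We discard finitely many of the rings $\mc O_l$, so that $\nu(A)$ and both tensor factors of $C$ are defined over all the others. Then $L_i$ is a left $\Lambda$-module, and $Y_l$ is an unfaithful right $A$-module.

We claim that $\delta_a$ induces a derivation $A\to L_i\otimes Y_l$. By \eqref{der-eq} it suffices to show that $q\Psi$ has entries in $\mc O_i\otimes\mc O_l$ for the relevant $\Psi$. This holds for $\nabla q\Psi=-C\Psi$. So the image of an entry of $q\Psi$ in $(D/\mc O_i)\otimes D$ has $V$-stable support in $D$, and must vanish. Its image in $\mc O_i\otimes(D/\mc O_l)$ then vanishes for the same reason.

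\begin{lemma}\label{rank-lem}
Fix $n$.
\begin{enumerate}
\item For each $i$ there is $\rho_i$ such that, for all large $l$ and all $0\ne a\in V^n$, the derivation into $L_i\otimes Y_l$ is inner by a tensor of rank at most $\rho_i$.
\item For each $\rho$, all large $l$, and all $0\ne a\in V^n$ with $L_l\ne0$, the derivation into $L_l\otimes Y_l$ is not inner by a tensor of rank at most $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ideal $\mf p=A\cap t_i\mc O_i$ kills $L_i$, so any derivation $\delta$ into $L_i\otimes Y_l$ is right $A$-linear on $\mf p$. Choose nonzero generators $z_1,\dots,z_r$ of $\mf p$ as a right ideal, and $s\ne0$ with $z_js\in z_1A$ for all $j$. For large $l$, both $z_1$ and $s$ act invertibly on $Y_l$. Subtract from $\delta$ the inner derivation given by $-\delta(z_1)z_1^{-1}$. The result $\delta'$ kills $z_1$, hence each $z_j$, hence $\mf p$. Then $\delta'(y)z_1=\delta'(yz_1)=0$ for all $y$, so $\delta'=0$. The rank of $\delta_a(z_1)$ is bounded independently of $a$ and $l$.

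(2) Suppose that there are counterexamples $a_l$ for infinitely many $l$. Take ultraproducts over these $l$, to obtain a field $k^*$, a domain $\mc O^*\supseteq D\otimes k^*$, a nonzero cyclic $\mc O^*$-module $L^*$, and $0\neq a\in V^n\otimes k^*$. Make $\mc Y=L^*\otimes_{k^*}\mc O^*$ a right $R$-module by the rule $(w\otimes f)(d\otimes d')=d'w\otimes fd$. By Corollary~\ref{flat-cor}(2), $\mc O^*$ is a direct limit of free $D\otimes k^*$-modules. Since $L^*\otimes_kD$ is free over $R$, the module $\mc Y$ is flat.

Let $\epsilon=1\otimes1\in\mc Y$, and let $a$ act on $\mc Y$ by left multiplication on $\mc O^*$. This action is injective and $R$-linear, and $\epsilon\nabla_a=-a\epsilon$. Because the ranks are bounded, our assumption gives
\[
\epsilon\delta_a=\Phi B+ay,\qquad\Phi\in\mc Y^\ell,\quad y\in\mc Y^{\ell g}.
\]
Write each $b_{v_1}^{-1}b_{v_i}$ as a right fraction. This yields a matrix $\Psi$ over $R$ whose left kernel in $Q^{\ell g}$ is exactly $Q^\ell B$. Multiplying the last equation by $\Psi$, using \eqref{der-eq} and cancelling $a$, we obtain $\epsilon\,(q\Psi)=y\Psi$.

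By flatness, $\epsilon\in\mc YI'$, where $I'=\{r\in R:rq\Psi\in R^{\ell g}\Psi\}$. This left ideal contains $I$, by \eqref{main-eq}, and is proper, by Lemma~\ref{H1-lem}. So $I'=I$. But the map $\mc Y\to L^*$ given by $w\otimes f\mapsto fw$ kills $\mc YI$ and does not kill $\epsilon$.
\end{proof}

\begin{proposition}\label{contra-prop}
Hypothesis~\ref{inf-hyp} is impossible.
\end{proposition}

\begin{proof}
Choose a finite-dimensional $U_0\ni1$ such that the entries of $C$, grouped into elements of $D\otimes W$, lie in $U_0\otimes W$. Discarding finitely many more rings, we may assume that every $\mc O_l$ contains $U_0$. Fix a large good $n$ and put $U=U_0V^n$. Then
\[
\dim VU/U\le n^{1+o(1)}<r,\qquad\text{where } r=h(n)-1 .
\]
For $a\in V^n$, the components of $\delta_a$ lie in $U\otimes W$.

The elements of $V^n$ that are algebraic in $\bar{\mc O}_l$ are those whose characteristic polynomial has coefficients in $k$. They form a Zariski closed set. Since $k$ is uncountable, Proposition~\ref{alg-prop} shows that this set is all of $V^n$ for large $l$. For such $l$, the determinant of $\bar{\mc O}_l$ restricts to a homogeneous polynomial on $V^n$ with coefficients in $k$.

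Choose $r$ of these rings in turn, each far enough along the sequence, and renumber them $1,\dots,r$. We can arrange that Lemma~\ref{rank-lem}(1) holds whenever $i<l$, and that Lemma~\ref{rank-lem}(2) holds for $l$ with $\rho=\sum_{i<l}\rho_i$. The $r$ determinants have a common zero $0\ne a\in V^n$. For this $a$, all of $L_1,\dots,L_r$ are nonzero. Let $L=\bigoplus L_i$, and let $\bar U$ be the diagonal image of $U$ in $L$.

Fix $l$. Choose a finitely generated submodule $M\subseteq Y_l$ that supports the derivation into $L\otimes Y_l$, and also the tensors from Lemma~\ref{rank-lem}(1) for $i<l$. It is residually finite-dimensional. We apply Lemma~\ref{inner-lem} with $\mc S=\mc C$. For each finite-dimensional quotient $F$ of $M$, the support $G_F\subseteq L$ projects onto a subspace of $\bigoplus_{i<l}L_i$ of dimension at most $\sum_{i<l}\rho_i$. By Lemmas~\ref{inner-lem}(2) and \ref{rank-lem}(2), its projection to $L_l$ has larger dimension for some $F$. Call this support $G_l$. It contains a vector whose first nonzero coordinate is the $l$th, and $VG_l\subseteq G_l+\bar U$.

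Let $G=\bar U+\sum G_l$, so that $\dim VG/G\le\dim VU/U<r$. Let $G^{(l)}\subseteq L_l$ be the space of $l$th coordinates of those vectors in $G$ whose earlier coordinates vanish. It is nonzero. Since $L_l$ has no nonzero finite-dimensional submodule, $(VG)^{(l)}\supseteq VG^{(l)}\supsetneq G^{(l)}$. Summing over $l$ gives $\dim VG/G\ge r$, a contradiction.
\end{proof}

\section{Summary theorem and a question}\label{summary-sec}

We now drop the standing hypotheses. The passage from finitely many curves to primitivity is a familiar argument; compare \cite{FS} and \cite{Be2}.

\begin{theorem}\label{final-thm}
Let $k$ be an uncountable algebraically closed field, and let $A$ be a finitely generated noetherian $k$-algebra which is a domain with $\GK A=2$. If $A$ is not PI, then it has finitely many curves and is left and right primitive. In all cases, a prime ideal of $A$ is primitive if and only if it is rational.
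\end{theorem}

\begin{proof}
Suppose that $A$ is not PI. By Proposition~\ref{contra-prop} it has finitely many curves. Choose $x\in A\setminus k$ lying in all of them. The elements $(x-\lambda)^{-1}\in D$, for $\lambda\in k$, are linearly independent, so only countably many lie in $A$. There are also only countably many height one primes of finite codimension. Hence we may choose $\lambda\ne0$ such that $x-\lambda$ is not a unit of $A$, but is a unit modulo every height one prime. Every nonzero prime contains one of height one. So a maximal right ideal containing $x-\lambda$ gives a faithful simple module, and likewise on the left.

Thus the zero ideal is primitive, and it is rational by Corollary~\ref{flat-cor}(1). In all remaining cases the prime in question has a PI factor ring, and there the Dixmier-Moeglin equivalence is standard; see \cite[Section 2]{BRS}.
\end{proof}

We have not treated prime rings with zero divisors, or fields that are not algebraically closed. Both are covered by \cite{Be2} when the growth is quadratic. Theorem~\ref{final-thm} also leaves out the third condition of Dixmier and Moeglin, which comes down to the following.

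\begin{question}
Let $A$ be as in Theorem~\ref{final-thm} and not PI. Does $A$ have only finitely many height one primes of finite codimension?
\end{question}

\end{document}
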